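\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_{p^n}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mxi}{\mathfrak{m}}
\newcommand{\Gm}{\Gamma}
\newcommand{\Lm}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Sg}{\Sigma}
\newcommand{\sm}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The Telescope Conjecture for Periodic Commutative Ring Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

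\begin{abstract}
 We prove the telescope conjecture, at all primes and heights, for all
 modules over any $E_\infty$ ring spectrum that is periodic or that
 kills a member of the $\alpha$-family.  More generally, an $E_\infty$
 ring over which the conjecture fails has a map to Morava $E$-theory
 that vanishes on all homotopy groups of nonzero degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime and $n$ a positive integer.  We say that a spectrum
$M$ satisfies the telescope conjecture at height $n$ if the map
\[ L_{T(n)}M \to L_{K(n)}M \]
is an equivalence.  Mahowald and Miller showed that this always holds
when $n=1$, whereas Burklund, Hahn, Levy and Schlank~\cite{bhls} found
counterexamples for every $n\geq 2$.  The basic positive result at a
general height is that the conjecture holds for $MU$-modules~\cite{ho},
and hence for spectra built from finitely many of them.  We will show
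that over an $E_\infty$ ring one needs no assumption about complex
orientations: a single suitable homotopy class of nonzero degree is
enough.

The reason lies in the Morava $E$-theory of symmetric groups.
Strickland's calculation~\cite{st} led to Rezk's description of power
operations~\cite{re}, and then to the cofreeness theorem of Burklund,
Schlank and Yuan~\cite{bsy} (found independently by Rezk).  With these
tools we show that such a class forces the Morava stabiliser group to
act with finite isotropy.  Most of our work goes into proving that
finite isotropy implies the telescope conjecture.  For this we rely on
the spectra $y(n)$ and the triple loop space method of Mahowald,
Ravenel and Shick~\cite{mrs}.  The idea of carrying that method over
to Ravenel's spectra $X(m)$ appears, conjecturally, in work of
Devalapurkar~\cite{dev}.

Two announced results are close to ours.  Burklund has announced a
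descendability theorem, which is quoted in~\cite{bhlm} and which
Carrick~\cite{ca} uses to obtain the telescope conjecture for spectra
of finite chromatic defect.  The descendability of $X(m)$ in
Theorem~\ref{thm-desc} should be credited to Burklund.  Burklund,
Clausen and Levy have announced that Morava $E$-theory is the Galois
closure of the $T(n)$-local sphere (see~\cite{cgt}), which is closely
related to the case of trivial isotropy in Theorem~\ref{thm-iso}.  We
have seen no proof of either announcement, and we use neither.

\subsection{General notation and conventions}

All spectra and simply connected spaces are localised at $p$.  We
write $H$ for the mod $p$ Eilenberg--Mac Lane spectrum and $\CA_*$ for
the dual Steenrod algebra, with Milnor's generators $\xi_k$ and
$\tau_k$.  If $p=2$ then $\tau_k$ means Milnor's generator of degree
$2^{k+1}-1$ and $\xi_k$ means $\tau_{k-1}^2$, so that the odd primary
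coproduct formulae remain valid.

Let $E$ be the Morava $E$-theory of the Honda formal group of height
$n$ over $\Fq$, and $\mxi$ the maximal ideal of $E_0$, so
$E_*/\mxi=\Fq[u^{\pm 1}]$.  We put $v=u^{p^n-1}$.  The endomorphisms
of the formal group form the maximal order $\OO_\Delta$ of a division
algebra $\Delta$.  The groups $\Gm_0=\OO_\Delta^\times$ and
$\Gm=\Gm_0\rtimes\operatorname{Gal}(\Fq/\Fp)$ act on $E$ by $E_\infty$
maps~\cite{gh}.  The open subgroup $1+p^2\OO_\Delta$ is torsion-free.
For a perfect $\Fq$-algebra $L$ we write $E(L)$ for the corresponding
Lubin--Tate spectrum.

We fix a finite $E_2$ ring spectrum of type $n$ (see~\cite{bu}) and
write $T$ for its $L_n^f$-localisation.  This is a $v_n$-telescope and
an $E_2$ ring.  For any ring spectrum $A$ under $T$, the ideal $\mxi$
acts nilpotently on $E_*A$, and $\Gm$ acts with open stabilisers.  The
nilpotence theorem~\cite{dhs,hs} has the following consequences for an
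$E_1$ ring $A$ under $T$.
\begin{itemize}
 \item[(N1)] An element of $\pi_*A$ with zero image in $K(n)_*A$ is
  nilpotent.
 \item[(N2)] A finite $A$-module with no $E$-homology is zero.  In
  particular, a map of finite free $A$-modules is an equivalence if it
  induces an isomorphism on $E_*(-)/\mxi$.
\end{itemize}
(For (N2), apply the theorem to the endomorphism ring of the module.)

We write $\CN(B)$ for the thick subcategory generated by all spectra
of the form $B\sm Z$.  We call a ring spectrum $B$ \emph{descendable}
if $T\in\CN(B)$.

\subsection{Statement of results}

The class $v_1^t\in MU_*/p$ lifts to $\pi_*(S/p)$ for all $t>0$ if $p$
is odd, and for $t\equiv 0,1\pmod 4$ if $p=2$.  For such $t$ we write
$\alpha_t\in\pi_{2t(p-1)-1}S$ for the Bockstein of a lift.

\begin{theorem}\label{thm-main}
 Let $R$ be an $E_\infty$ ring spectrum.  Suppose that every
 $E_\infty$ map $R\to E(L)$, with $L$ an algebraically closed field,
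 is nonzero on $\pi_j$ for some $j\neq 0$.  Then $T\sm R\in\CN(MU)$,
 and
 \[ L_{T(n)}M=L_{K(n)}M \qquad\text{for every $R$-module $M$.} \]
 The hypothesis holds at every height if either
 \begin{itemize}
  \item[(a)] $\pi_*R$ contains a unit of nonzero degree, or
  \item[(b)] some $\alpha_t$ maps to zero in $\pi_*R$.
 \end{itemize}
 In these cases $L_n^fM=L_nM$ for all $n$ and all $R$-modules $M$.
\end{theorem}

Thus any $E_\infty$ counterexample to the telescope conjecture detects
every $\alpha_t$.  Commutativity matters here: the periodic $E_2$ ring
$\bigvee_{k\in\mathbb{Z}}S^{2k}$ has modules that violate the
conjecture for all $n\geq 2$, because every spectrum is a retract of
one of its modules.

The proof is arranged as follows.  Section~\ref{sec-thom} collects
facts about $X(m)$ and $y(n)$.  In Section~\ref{sec-lift} we show that
$v_{n+i}$ lifts, modulo decomposables, to $\pi_*(X(p^i)\sm y(n))$.
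Connectivity alone would only give a lift to $X(p^{n+i})$, and this
gain of $n$ steps is the heart of the paper.  It realises, in
homotopy, the Artin--Schreier polynomial in the last generator of
$E_*X(p^i)$.  In Section~\ref{sec-desc} we prove that $X(m)\sm y(n)$
is descendable.

Descendability implies that invariant classes in $E$-homology become
homotopy classes after taking enough $p$'th powers.  In
Section~\ref{sec-iso} we use the Artin--Schreier polynomials to remove
these powers again, and so prove the telescope conjecture for rings
with finite isotropy.  Section~\ref{sec-ext} uses symmetric groups to
bound the isotropy of free $E_\infty$ rings, and
Section~\ref{sec-proof} puts the pieces together.

\section{Thom spectra}\label{sec-thom}

Let $X(m)$ be the Thom spectrum of $\Om SU(m)\to BU$, as
in~\cite{dhs}.  It is an $E_2$ ring with
$E_*X(m)=E_*[b_1,\ldots,b_{m-1}]$, where $|b_l|=2l$, and similarly for
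$H$.  The cofibre of $X(m)\to MU$ has no cells below dimension $2m$.
As an $X(m)$-module, $X(m+1)$ has one cell for each power of $b_m$.

Let $v_k$ be the coefficient of $x^{p^k}$ in the $p$-series of $MU$.
The $v_k$ with $k>0$, together with classes $x_l$ of degree $2l$ for
$l+1$ not a power of $p$, are polynomial generators of $MU_*$.  The
Hurewicz image of $x_l$ is a unit multiple of $b_l$ plus a polynomial
in earlier $b$'s.  For such $l$ it follows that $X(l+1)$ is free over
$X(l)$ on the powers of $x_l$.  In $E_*MU/\mxi$, the $p$-series is the
conjugate of $vx^{p^n}$ by $\sum b_lx^{l+1}$.  Hence $v_k\mapsto 0$
for $k<n$, and $v_n\mapsto v$, and
\begin{equation}\label{eq-lang}
 v_{n+i}\mapsto \pm\bigl(v\,b_{p^i-1}^{p^n}-v^{p^i}b_{p^i-1}\bigr)
   +(\text{a polynomial in } b_1,\ldots,b_{p^i-2}).
\end{equation}

Iterating the $p$'th James--Hopf map gives the $p$-local fibrations of
James and Toda:
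\[ J_{p^j-1}S^{2d}\to\Om S^{2d+1}\to\Om S^{2dp^j+1}. \]
The algebra $H_*\Om J_{p^j-1}S^{2d}$ is the subalgebra of
$H_*\Om^2S^{2d+1}$ generated by odd classes of degree $2dp^a-1$ for
$0\leq a<j$ and even classes of degree $2dp^a-2$ for $1\leq a\leq j$.
It is free over the polynomial ring on the even classes, and the
square-free monomials in the odd classes form a basis.  (If $p=2$, the
even classes are the squares of the odd ones.)  See~\cite{clm,mrs}.

The unit $1-p$ determines a map $\mu\colon\Om S^3\to B^2GL_1(S)$.  By
a theorem of Mahowald and Hopkins, the Thom spectrum of $\Om\mu$ is
$H$; see~\cite{ab}, which is also our reference for multiplicative
Thom spectra.  (Strictly, to use $\mu$ on $p$-local spaces we should
work over the $p$-complete sphere.  This makes no difference, as the
resulting Thom spectra are $p$-torsion.)  The Thom spectrum of
$\Om J_{p^i-1}S^2$ is an $E_1$ ring $y(i)$, whose homology is the
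subalgebra of $\CA_*$ generated by $\tau_0,\ldots,\tau_{i-1}$ and
$\xi_1,\ldots,\xi_i$.  We abbreviate $y(n)$ to $y$.  The fibre of
$y\to H$ has no homotopy below degree $2p^n-2$.

The ring $H_*X(p^n)$ contains the classes
$\sigma_1,\ldots,\sigma_n\in H_*BP\subset H_*MU$ that map to
$\xi_1,\ldots,\xi_n$.  It is polynomial on these and the $x_l$ with
$l<p^n$.  Let $P$ be the smash product over $X(p^n)$ of the modules
$X(p^n)/v_a$ for $0\leq a<n$.

\begin{lemma}\label{lem-P}
 There are classes $s_1,\ldots,s_n\in\pi_*(X(p^n)\sm y)$ lifting the
 classes $\sigma_l\in\pi_*(X(p^n)\sm H)$, and a splitting of
 $X(p^n)$-modules
 \[ X(p^n)\sm y\simeq\bigvee_\alpha s^\alpha P, \]
 indexed by the ordered monomials $s^\alpha$.  In particular,
 $\pi_*(MU\sm y)$ is free over $MU_*/(v_0,\ldots,v_{n-1})$ on these
 monomials.
\end{lemma}
\begin{proof}
 The lifts exist, and $v_0,\ldots,v_{n-1}$ vanish in
 $\pi_*(X(p^n)\sm y)$, by the connectivity of $y\to H$.  Multiplying
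 nullhomotopies gives a map $P\to X(p^n)\sm y$.  Apply
 $H\sm_{X(p^n)}(-)$.  As usual, the cell attached along $v_a$ maps to
 $\tau_a\in H_*y$, up to a unit and decomposables.  The $s_l$ map to
 polynomial generators of $\Fp[\xi_1,\ldots,\xi_n]$.  The cells of the
 wedge therefore map to a basis of $H_*y$.
\end{proof}

\begin{definition}
 Let $n\leq i<r$.  Give connective Morava $K$-theory $k(r)$ the
 structure of an $E_1$ algebra over $MU$, as in~\cite{an}.  The ring
 $y(i)$ is built from $E_1$ cells of dimension at most $2p^i-3$, so
 $y(i)\to H$ lifts to an $E_1$ map $y(i)\to k(r)$.  We fix such a
 lift.  The resulting ring map $MU\sm y(i)\to k(r)$ induces
 \[ e\colon\pi_{2p^r-2}(MU\sm y(i))\to\Fp. \]
 This sends $v_r$ to $1$ and kills all products of elements of
 positive degree.  We also write $e$ for its composite with any
 evident ring map into $MU\sm y(i)$.
\end{definition}

For any $d>1$, let $\theta_a\in H_{2dp^a-2}\Om^3S^{2d+1}$ be obtained
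from the bottom class by applying the top Dyer--Lashof operation $a$
times.  It lies in the Snaith summand of weight $p^a$, and its double
homology suspension is nonzero, so its suspension is
indecomposable~\cite{clm}.  The connecting map
$\Om^3S^{2p^i+1}\to\Om J_{p^i-1}S^2$ is canonically null in
$\Om^2S^3$, so it gives a stable map $\Om^3S^{2p^i+1}_+\to y(i)$.  The
following use of this map comes from~\cite{mrs}.

\begin{lemma}\label{lem-mrs}
 Let $i\geq n$ and $1\leq a\leq n$.  Then $\theta_a$ lifts to a class
 $\tilde\theta_a\in y_*\Om^3S^{2p^i+1}$.  Let $w$ be its image under
 \[ y\sm\Om^3S^{2p^i+1}_+\to y\sm y(i)\to y(i). \]
 The extension of $y(i)\to H$ over a cell attached along $w$ carries
 that cell to an indecomposable of $\CA_*$, and $e(w)\neq 0$.
\end{lemma}
\begin{proof}
 Put $N=2p^{i+a}-2$.  The cells of the Snaith summand have dimension
 at least $N-(2p^a-2)$, so $\theta_a$ lifts by the connectivity of
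 $y\to H$.  The nullhomotopy gives a map from the cone on
 $\Om^3S^{2p^i+1}$ to $H$, and thus an element of $\pi_{N+1}(H,y(i))$
 with boundary $w$.  Modulo decomposables, its Hurewicz image is the
 image of the cone on $\theta_a$.  The ring map
 $\CA_*\simeq H_*\Om^2S^3\to H_*\Om^2S^{2p^i+1}$ sends this to the
 suspension of $\theta_a$, so it is indecomposable.  If $e(w)$ were
 zero, the extension over the cell would factor through $k(i+a)$.
 However, $H_*k(i+a)\subset\CA_*$ contains no indecomposable of degree
 $N+1$.
\end{proof}

\section{Lifting the classes $v_{n+i}$}\label{sec-lift}

\begin{theorem}\label{thm-lift}
 For each $i>n$ there is a class
 $c_i\in\pi_{2p^{n+i}-2}(X(p^i)\sm y)$ with $e(c_i)\neq 0$.
\end{theorem}

Lemma~\ref{lem-mrs} gives such a class in $y(i)$, where
$v_n,\ldots,v_{i-1}$ have unfortunately been killed.  We will deform
the Thom spectrum so that these classes are set equal to new variables
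instead.  The deformation only exists over a finite skeleton, but that
skeleton is just large enough.  The proof follows
Lemma~\ref{lem-Mbar}.

Put $d=p^n$ and $j=i-n$, and in this section write $X=X(p^{i+1}-1)$.
Both $X$ and $Y=X\sm y$ have no odd homotopy below degree
$2p^{i+1}-3$, by comparison with $MU$ and $MU\sm y$.  Consider the
James--Hopf maps
\[ \Om S^3\xrightarrow{h}\Om S^{2d+1}\xrightarrow{h'}\Om S^{2p^i+1}. \]
Let $B=J_dS^{2p^i}\subset\Om S^{2p^i+1}$, and let $B'$ and $B''$ be
its homotopy preimages in $\Om S^{2d+1}$ and $\Om S^3$.  Their fibres
over $B$ are $F'=J_{p^j-1}S^{2d}$ and $F''=J_{p^i-1}S^2$.  The space
$B'$ has dimension $2d\omega_0$, where
\[ \omega_0=p^i+p^j-1\leq p^{i+1}-1. \]

Let $A=X[t_0,\ldots,t_{j-1}]$ be the weight-graded $E_2$ ring in which
$X$ has weight zero and $t_a$ has weight $p^a$ and degree $2dp^a-2$.
Such polynomial rings, and the style of obstruction theory in the next
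lemma, are taken from~\cite{hw}.  We write $H[t]=H\sm_XA$.

\begin{lemma}\label{lem-beta}
 There is an $E_2$ map $\beta\colon\Sg^\infty\Om^2B'_+\to A$ whose
 composite with $A\to X$ is the augmentation, and which induces a
 surjection $H_*\Om^2F'\to\pi_*H[t]=\Fp[t_0,\ldots,t_{j-1}]$.
\end{lemma}
\begin{proof}
 The spectrum $Z=\Sg^\infty\Om^3S^{2d+1}_+$ is the free $E_3$ ring on
 a class of degree $2d-2$, to which we give weight one.  Its double
 bar construction is $\bigvee_\omega S^{2d\omega}$.  As a graded $E_2$
 ring it therefore has one cell in each weight $\omega>0$, of
 dimension $2d\omega-2$ (see~\cite{gkr}).  Let $Z'$ be the $E_2$ ring
 built from the cells of weight at most $\omega_0$.

 We construct a graded $E_2$ map $Z'\to A$ one cell at a time.  A
 monomial $t^\alpha$ of weight $\omega$ has degree
 $2d\omega-2|\alpha|$, where $1\leq|\alpha|\leq\omega$.  The
 obstruction in weight $\omega$ thus lies in a sum of groups
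 $\pi_{2|\alpha|-3}X$, and these vanish when $\omega\leq\omega_0$.  If
 $\omega=p^a$ with $a<j$, we may alter the extension by $t_a$.  As
 $\theta_a$ has nonzero double suspension, this alters its image in
 $\Fp[t]$ by a nonzero multiple of $t_a$.  We can therefore arrange
 that $\theta_0,\ldots,\theta_{j-1}$ map to generators of $\Fp[t]$.

 The cofibre of $Z'\to Z$ has no cells below dimension
 $2d(\omega_0+1)-2$, so the map $B'\to B^2GL_1(Z)$ lifts to
 $B^2GL_1(Z')$.  This gives $\beta$.  The composite $Z'\to X$ is the
 augmentation because it is graded, and the classes $\theta_a$ with
 $a<j$ come from $\Om^2F'$ by connectivity.
\end{proof}

We regard $\beta$ as a map $B'\to B^2GL_1(A)$, and multiply $\beta h$
by $\mu$ to get a map $B''\to B^2GL_1(A)$.  Let $M$ be the Thom
spectrum of its restriction to $\Om F''$, which is an $E_1$ algebra
over $A$.  Restricting to the fibre of $h$, and killing the $t_a$,
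give ring maps
\[ Y\to A\sm y\to M\to M\sm_AX=X\sm y(i), \]
whose composite is the evident one.

Let $\ov M$ be the Thom spectrum of
$\Om\beta\colon\Om F'\to BGL_1(H[t])$.  As $\mu$ becomes trivial over
$H$, the map $h$ induces a ring map $M\to\ov M$.  By taking Thom
spectra along the fibres of $\Om F''\to\Om F'$, we can express $M$ as
the colimit over $\Om F'$ of a system of free right
$(A\sm y)$-modules of rank one.  Since $(A\sm y)\sm_YH=H[t]$, this
identifies $\ov M$ with $M\sm_YH$.

\begin{lemma}\label{lem-Mbar}
 The ring $\Pi=\pi_*\ov M$ is concentrated in even degrees, and is
 generated by elements of degree at most $2p^i-2$.
\end{lemma}
\begin{proof}
 The module $\ov M$ is the homotopy orbit spectrum for an action of
 $\Om^2F'$ on $H[t]$, so the composite $H_*\Om^2F'\to\Fp[t]\to\Pi$ is
 the augmentation.  By Lemma~\ref{lem-beta}, each $t_a$ maps to zero
 in $\Pi$.  On the other hand, the iterated cofibre of the $t_a$ on
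 $\ov M$ is the ring $H\sm\Om F'_+$.  It follows that $\Pi$ is a
 subring of $\Pi'=H_*\Om F'$, and that $\Pi'$ is free over $\Pi$ on
 $2^j$ classes, of degrees $\sum_{a\in I}(2dp^a-1)$ for
 $I\subseteq\{0,\ldots,j-1\}$.  Comparing Poincar\'e series shows that
 $\Pi$ is even.

 None of these degrees equals $2dp^a-2$: the sum is larger if $I$ has
 an element $\geq a$, and smaller otherwise.  The even generators of
 $\Pi'$ therefore lie in $\mathfrak{a}\Pi'$, where $\mathfrak{a}$ is
 the ideal of $\Pi$ generated by elements of positive degree at most
 $2p^i-2$.  Thus
 \[ 2^j\dim(\Pi/\mathfrak{a})=\dim(\Pi'/\mathfrak{a}\Pi')\leq 2^j, \]
 so $\mathfrak{a}$ is the augmentation ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lift}]
 The connecting map $\Om^2B\to\Om F''$ is null in $\Om B''$, so it
 gives a stable map $\Om^2B_+\to M$.  The class $\tilde\theta_n$ of
 Lemma~\ref{lem-mrs} has degree $2p^id-2$, so it comes from
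 $y_*\Om^2B$.  Using $y\sm M\to M$ we obtain a class in $\pi_*M$ that
 lifts $w\in\pi_*y(i)$.  We call it $w$ again, and note that
 $e(w)\neq 0$.

 By Lemma~\ref{lem-Mbar}, the right $Y$-module $M$ has only even
 cells.  Those of dimension at most $2p^i-2$ are attached trivially,
 as $Y$ has no odd homotopy in that range.  The generators of $\Pi$
 therefore lift to $\pi_*M$.  Choose monomials $m_\alpha$ in these
 lifts that map to a basis of $\Pi$, with $m_0=1$.  They form a basis
 of $M$ over $Y$, so $w=\sum m_\alpha a_\alpha$ with
 $a_\alpha\in\pi_*Y$.  Every term except $a_0$ is a product of
 elements of positive degree, so $e(a_0)\neq 0$.

 Finally, $X$ is free over $X(p^i)$ on monomials in the $x_l$ with
 $p^i\leq l<p^{i+1}-1$.  Expand $a_0$ in this basis, and let $c_i$ be
 the constant term.  The other terms are again killed by $e$.
\end{proof}

\begin{corollary}\label{cor-AS}
 Let $i>n$ and $m=p^i-1$, and put $\Lm=E_*(X(m)\sm y)/\mxi$ and
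 $b=b_m$.
 \begin{itemize}
  \item[(a)] After rescaling by $\Fp^\times$, the image of $c_i$ in
   $\Lm[b]$ lies in $vb^{p^n}-v^{p^i}b+\Lm$.
  \item[(b)] Let $F\subset X(m+1)$ be the $X(m)$-module formed by the
   first $p^n$ cells.  Then $T\sm y\sm F\to T\sm y\sm X(m+1)$ has a
   retraction that is linear over $T\sm y\sm X(m)$.
 \end{itemize}
\end{corollary}
\begin{proof}
 By Lemma~\ref{lem-P}, the image of $c_i$ in $\pi_*(MU\sm y)$ is a
 nonzero multiple of $v_{n+i}$ plus a polynomial in the $s_l$, the
 $x_l$ and the $v_k$ with $k<n+i$.  The ring $E_*(MU\sm y)/\mxi$
 retracts onto $\Lm[b]$ by killing the $x_l$ with $l>m$ and the
 $b_{p^k-1}$ with $k>i$.  This retraction carries that polynomial into
 $\Lm$, so (a) follows from~\eqref{eq-lang}.

 The degree of $c_i$ is $2mp^n+2p^n-2$, and $2p^n-2<2m$.  By cellular
 approximation, right multiplication by $c_i$ on $y\sm X(m+1)$ carries
 the first $a$ cells into the first $a+p^n$, for all $a$.  By (a) and
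 (N2), the induced maps on filtration quotients become equivalences
 after smashing with $T$.  The projection to $T\sm y\sm X(m+1)/F$
 therefore has a section.
\end{proof}

\section{Descendability}\label{sec-desc}

\begin{theorem}\label{thm-desc}
 The rings $X(m)\sm y$ and $X(m)$ are descendable for all $m$.
\end{theorem}

We first give a criterion in terms of Margolis homology $H(-;Q_n)$,
and then construct an $X(p^n)$-module to which it applies.  Put
$\delta=|Q_n|=2p^n-1$.  Let $\CA(n)$ be the usual finite subalgebra of
the Steenrod algebra, containing $Q_0,\ldots,Q_n$.  The cohomology of
the exterior algebra on $Q_n$ is $\Fp[q]$, with
$q\in\Ext^{1,\delta}$.

\begin{lemma}\label{lem-V}
 There is a finite complex $V$ of type $n$, with bottom cell in
 dimension zero, such that $H^*V$ is a free module over
 $\CA(n)/(Q_n)$ and the Atiyah--Hirzebruch spectral sequence for
 $K(n)_*V$ collapses.  It has a $v_n$ self map $\tilde v$ whose
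 representative in the Adams spectral sequence restricts over $\CA(n)$
 to multiplication by a lift of some power of $q$ to
 $\Ext_{\CA(n)}(\Fp,\Fp)$.
\end{lemma}
\begin{proof}
 This is Smith's construction.  The Hopf algebra $H_*y$ surjects onto
 the dual of $\CA(n)/(Q_n)$, so $H^*y$ is free over that algebra.  A
 large minimal skeleton $W$ of $y$ thus has $H^*W=U\oplus U'$, where
 $U'$ is free on the bottom class.  By~\cite[Appendix C]{ra} there is
 an idempotent $\epsilon\in\mathbb{Z}_{(p)}[\Sg_k]$ that is nonzero on
 $(H^*W)^{\ot k}$ and zero on $U^{\ot k}$.  The cohomology of
 $\epsilon W^{\sm k}$ is then nonzero and free, and we take $V$ to be
 a desuspension of this.  The Atiyah--Hirzebruch spectral sequence
 collapses for $y$, whose homology is generated in degrees below
 $\delta$, and hence for $W$ and $V$.  Thus $V$ is strongly of type
 $n$, and the self map is the one constructed
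 in~\cite[Section 6.3]{ra} or~\cite[Section 4]{hs}.
\end{proof}

Let $\iota\colon S\to V'=\tilde v^{-1}V$ be the inclusion of a bottom
cell.  It is nonzero in $K(n)$-homology.

\begin{lemma}\label{lem-phantom}
 Let $\phi\colon N\to Z$ be a map of bounded below spectra of finite
 type.  Suppose that $H(H_*N;Q_n)$ lies in degrees at most $a$, and
 that $Z$ is $a$-connected.  Then $\iota\sm\phi\colon N\to V'\sm Z$ is
 a phantom map.
\end{lemma}
\begin{proof}
 For a bounded below comodule $M$, put
 $\CE^{s,t}(M)=\tilde v^{-1}\Ext^{s,t}_{\CA_*}(\Fp,H_*V\ot M)$, and
 call $t-\delta s$ the weight.  Let $U=\CA_*\square_{\CA(n)_*}\Fp$, so
 that $\ov U=U/\Fp$ lies in degrees greater than $\delta$.  By change
 of rings,
 \[ \CE(M\ot U)=\Fp[q^{\pm 1}]\ot G\ot H(M;Q_n) \]
 for a vector space $G$ in nonnegative degrees.  There are exact
 sequences
 \begin{equation}\label{eq-exact}
  \CE^{s-1,t}(M\ot\ov U)\to\CE^{s,t}(M)\to\CE^{s,t}(M\ot U).
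 \end{equation}
 Their unlocalised versions show, by induction on $s$, that the $\Ext$
 groups vanish in weights below the bottom degree of $M$.

 Let $N^b$ be the $b$-skeleton in a minimal cell structure, let
 $(N^b)^\vee$ be its dual, and put $M_b=H_*((N^b)^\vee\sm Z)$.  The
 inclusion $N^b\to N^{b+\delta}$ is zero on Margolis homology in
 degrees above $a$, so $M_{b+\delta}\to M_b$ is zero on Margolis
 homology in degrees at most $0$.  The induced map on
 $\CE(-\ot\ov U^{\ot r}\ot U)$ is therefore zero in weights at most
 $r\delta$.  Applying~\eqref{eq-exact} $r$ times, we see that in
 weights at most $0$, the image of $\CE^{s,t}(M_{b+r\delta})$ in
 $\CE^{s,t}(M_b)$ comes from $\CE^{s-r,t}(M_b\ot\ov U^{\ot r})$.  This
 group vanishes for large $r$.  In particular, the tower
 $\{\CE^{s,s}(M_b)\}_b$ is pro-zero for each $s\geq 0$.

 Give $\pi_0(V'\sm(N^b)^\vee\sm Z)$ the localised Adams filtration.
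 Its $s$'th quotient is a subquotient of $\CE^{s,s}(M_b)$, and its
 $s$'th stage is zero for large $s$ by the vanishing line above.  The
 restrictions of $\iota\sm\phi$ give compatible elements of filtration
 at least $0$.  If they all have filtration at least $s\geq 0$, then
 they all have filtration at least $s+1$, because the tower is
 pro-zero.  They are therefore all zero.
\end{proof}

\begin{proposition}\label{prop-criterion}
 Let $N$ be bounded below and of finite type.  If $H(H_*N;Q_n)$ is
 finite-dimensional and $K(n)_*N\neq 0$, then $T\in\CN(N)$.
\end{proposition}
\begin{proof}
 Choose $a$ as in the lemma.  The Margolis homology of $N/N^a$ lies in
 degrees at most $a+\delta$, so both of the maps
 \[ N\to V'\sm N/N^a\to V'\sm V'\sm N/N^{a+\delta} \]
 are phantom, and their composite is zero~\cite{cs}.  Thus
 $\iota\sm\iota\sm 1$ factors through a map
 $N\to C=V'\sm V'\sm N^{a+\delta}$, which must be injective on
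 $K(n)$-homology.  Choose $b$ so that $K(n)_*N^b\to K(n)_*N$ is
 nonzero.  The adjoint map $g\colon L_n^fS\to(N^b)^\vee\sm C$ is
 nonzero on $K(n)$-homology, and factors through an object of
 $\CN(N)$.

 Let $\phi\colon J\to L_n^fS$ be the fibre of $g$.  Then $J$ is a
 dualisable $L_n^fS$-module and $K(n)_*\phi=0$.  Applying (N1) to the
 tensor algebra on the dual of $J$, we find that $T\sm\phi^{\sm s}=0$
 for some $s$.  Modulo the ideal $\CN(N)$ we have $g=0$, so $\phi$ and
 $T\sm\phi^{\sm s}$ become split epimorphisms.  This means that $T$
 becomes zero.
\end{proof}

\begin{proposition}\label{prop-N}
 There is an $X(p^n)$-module $N$ that satisfies the hypotheses of
 Proposition~\ref{prop-criterion}.
\end{proposition}
\begin{proof}
 Write $X=X(p^n)$ and $C=H_*y$.  For $1\leq l\leq n$, let
 $w_l\in\pi_{2p^{n+l}-2}y$ be given by Lemma~\ref{lem-mrs} with $i=n$
 and $a=l$.  We start by computing $Q_n$ on the homology of the left
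 $y$-module $y/w_l$.  This is a subcomodule $C\oplus Cz\subset\CA_*$
 with $z$ indecomposable and $\psi(z)\in 1\ot z+\CA_*\ot C$.  The
 image of $z$ in the Hopf algebra $\CA_*/\!/C$ is therefore primitive.
 Primitives of odd degree inject into the indecomposables, so after
 rescaling this image is $\tau_{n+l}$.  The right coaction of
 $\CA_*/\!/C$ then sends $z$ to $z\ot 1+1\ot\tau_{n+l}$.  Define
 $z_0,\ldots,z_n$ recursively by
 \[ \tau_{n+l}=\sum_{a=0}^l\xi_{l-a}^{p^{n+a}}z_a. \]
 Milnor's formula shows that $z_l$ has the same coaction property, so
 $z-z_l\in C$.  The derivation $Q_n$ sends $\tau_n$ to $1$ and kills
 the other Milnor generators.  Hence $Q_nC=0$ and
 $Q_nz=\bar\xi_l^{\,p^n}$, where $\bar\xi_l$ is the conjugate of
 $\xi_l$.

 Let $f_l$ be the $X$-linear self map of $P$ that includes $P$ in
 $X\sm y$, multiplies by $w_l$, and projects back using
 Lemma~\ref{lem-P}.  Let $N$ be the smash product over $X$ of the
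 cofibres $P/f_l$ for $1\leq l\leq n$ and the modules $X/x_k$ for
 $k<p^n$.

 The projection identifies $H_*P$ with $(H_*X\ot C)/(s_1,\ldots,s_n)$.
 The Hurewicz image of $s_l$ is given by the coaction on $\sigma_l$.
 In this quotient $\bar\xi_l$ therefore equals an element
 $\sigma'_l\in\Fp[\sigma_1,\ldots,\sigma_n]$ that is $\pm\sigma_l$
 modulo decomposables.  As a complex under $Q_n$, the module
 $H_*(P/f_l)$ is thus the cone of $(\sigma'_l)^{p^n}$ on the finite
 free $H_*X$-module $H_*P$.  It follows that $H_*N$ is a finite sum of
 shifts of the Koszul complex of the elements $(\sigma'_l)^{p^n}$ over
 $\Fp[\sigma_1,\ldots,\sigma_n]$.  Its homology is finite-dimensional.

 Let $\ov w_l\in MU_*/(v_0,\ldots,v_{n-1})=\pi_*(MU\sm_XP)$ be the
 image of the bottom cell under $f_l$.  As $e(w_l)\neq 0$, we can use
 lifts of the $\ov w_l$ as polynomial generators of $MU_*$ in place of
 $v_{n+1},\ldots,v_{2n}$.  Invert $v_n$ in $MU$, and kill $p$ and all
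 the other generators.  The result is an $MU$-ring spectrum $K$ whose
 homotopy is a graded field, and which is a wedge of suspensions of
 $K(n)$.  The map $f_l$ kills the bottom class of $K\sm_XP$, so
 $K\sm_XP/f_l\neq 0$.  We also have $K\sm_XX/x_k\neq 0$, so the
 K\"unneth theorem gives $K\sm_XN\neq 0$.  Hence $K\sm N\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-desc}]
 It suffices to treat $X(p^i)\sm y$ for $i\geq n$.  The two
 propositions show that $X(p^n)$ is descendable.  By (N1), the classes
 $v_0,\ldots,v_{n-1}$ are nilpotent on $T\sm X(p^n)$, so this spectrum
 lies in $\CN(P)$.  Lemma~\ref{lem-P} now gives the case $i=n$.

 For $i>n$, take $m$ and $F$ as in Corollary~\ref{cor-AS}, and let
 $\phi\colon J\to X(m)$ be the fibre of $X(m)\to F$.  This is null as
 a module map after smashing with $K(n)$.  By (N1), some tensor power
 of $\phi$ over $X(m)$ is null after smashing with $T$.  Thus
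 $T\sm y\sm X(m)$ lies in the thick subcategory generated by the
 spectra $T\sm y\sm J^{\ot r}\sm_{X(m)}F$.  By
 Corollary~\ref{cor-AS}(b), these are retracts of modules over
 $y\sm X(p^i)$.  As $X(p^{i-1})$ is a retract of $X(m)$, the claim
 follows by induction.
\end{proof}

\section{Rings with finite isotropy}\label{sec-iso}

\begin{theorem}\label{thm-iso}
 Let $A$ be an $E_2$ ring under $T$.  Suppose that every ring map from
 $E_0A/\mxi$ to a field has finite stabiliser in $\Gm$.  Then
 $A\in\CN(MU)$.
\end{theorem}

We need two lemmas.  The first is the $p$'th power argument
of~\cite{hs}, which Theorem~\ref{thm-desc} makes available for
arbitrary rings.

\begin{lemma}\label{lem-frob}
 Let $A$ be any $E_2$ ring under $T$, and let $a\in E_*A/\mxi$ be a
 $\Gm$-invariant element of even degree.  Then $a^{p^k}$ comes from
 $\pi_*A$ for all large $k$.
\end{lemma}
\begin{proof}
 We freely replace $a$ by its $p$'th power.  As $\mxi$ acts
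 nilpotently, we may assume that $a$ lifts to an invariant element of
 $E_*A$.  By Morava's change of rings theorem~\cite{de}, this comes
 from a primitive in $MU_*A$.  For large $m$, it therefore comes from
 the zero line of the $E_2$ page of the $X(m)$-based Adams spectral
 sequence for $A$.  We have $A\in\CN(X(m))$ by Theorem~\ref{thm-desc},
 so this spectral sequence converges to $\pi_*A$ and has a horizontal
 vanishing line at a finite page~\cite{ma}.  Its pages are graded
 commutative rings killed by some $p^N$, so the $p^N$'th power of any
 even class survives to the next page.  After finitely many steps we
 reach a permanent cycle.
\end{proof}

\begin{lemma}\label{lem-90}
 Let $A$ be as in Theorem~\ref{thm-iso}, let $m\geq p^{2n}$, and let
 $\Lm$ be the even part of $E_*(A\sm X(m))/\mxi$.  Then the coset
 $b_m+\Lm\subset E_*(A\sm X(m+1))/\mxi$ contains a homogeneous
 $\Gm$-invariant element.
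\end{lemma}
\begin{proof}
 Let $x$ be a map from the ungraded ring $\Lm$ to an algebraically
 closed field.  If $g\in\Gm$ fixes $x$, then it fixes $\Fq$ and the
 values of $u,b_1,\ldots,b_{m-1}$.  It is thus an automorphism of the
 formal group that agrees with the identity through degree $m$, so
 $g\in 1+p^2\OO_\Delta$.  It also has finite order by hypothesis, so
 $g=1$.

 Choose an open normal subgroup $U$ fixing $b_m$.  The extensions to
 $\Lm$ of a geometric point of $\Lm^U$ form a single $U$-orbit, so the
 maps $xg|_{\Lm^U}$ for $g\in\Gm/U$ are distinct, and hence linearly
 independent.  Thus no $x$ kills the image of the trace
 $\Lm^U\to\Lm^\Gm$.  As $\Lm$ is integral over $\Lm^\Gm$, there is an
 element $\lambda\in\Lm^U$ of trace one, which we may take to have
 degree zero.  We have $gb_m\in b_m+\Lm$ for all $g$, so
 $\sum_{g\in\Gm/U}g(\lambda b_m)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-iso}]
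 Put $B_m=A\sm y\sm X(m)$.  We claim that $B_m\to B_{m+1}$ has a
 retraction whenever $m\geq p^{2n}$.  This is clear unless $m=p^i-1$,
 so we assume that $m$ has this form.  Put $\Lm'=E_*B_m/\mxi$, so that
 $E_*B_{m+1}/\mxi=\Lm'[b]$ with $b=b_m$ central.  The class
 $v_n\in\pi_*X(m)$ maps to $v$, and is invertible in $\pi_*B_m$ by
 (N2).

 Call a polynomial in $\Fp[v^{\pm 1}][b]$ \emph{good} if it differs by
 an element of $\Lm'$ from the image of a class in $\pi_*B_{m+1}$.
 The good polynomials form an $\Fp[v^{\pm 1}]$-module.  As they are
 central, this module is closed under $p$'th powers.  By
 Corollary~\ref{cor-AS}(a), the polynomial $b^{p^n}-v^mb$ is good.  It
 follows that for every $k$, the monomial $b^{p^{nk}}$ is congruent to
 a power of $v$ times $b$ modulo good polynomials.  On the other hand,
 Lemmas~\ref{lem-frob} and~\ref{lem-90} show that $b^{p^{nk}}$ is good
 for large $k$.  Therefore $b$ is good.

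 Choose $f\in\pi_{2m}B_{m+1}$ with image in $b+\Lm'$.  Consider the
 composite
 \[ \bigvee_{0\leq a<p^n}\Sg^{2ma}B_m\xrightarrow{(f^a)}B_{m+1}
     \to A\sm y\sm F, \]
 where the second map is the retraction provided by
 Corollary~\ref{cor-AS}(b).  Both ends have free $E$-homology over
 $E_*B_m$, and modulo $\mxi$ the map is unitriangular.  By (N2) it is
 an equivalence.  The summand $a=0$ is the unit map, so the claim
 follows.

 By the Milnor sequence, these retractions exhibit $B_{p^{2n}}$ as a
 retract of $A\sm y\sm MU$.  Finally, $A$ is a retract of $T\sm A$,
 which lies in $\CN(B_{p^{2n}})$ by Theorem~\ref{thm-desc}.
\end{proof}

\section{Extended powers of spheres}\label{sec-ext}

Let $R_0$ be the free $E_\infty$ ring on a set of classes of nonzero
even degrees $2k_\nu$.  It is a smash product of total extended powers
$\bigvee_rD_rS^{2k}$.  Here $D_rS^{2k}$ is the Thom spectrum of $k$
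times the complex permutation representation $V_r$ of $\Sg_r$.
By~\cite[Theorem 3.2]{st} and the Thom isomorphism, its completed
$E$-homology is even, finitely generated and free, and is dual to its
cohomology.  Put
\[ \Lm=\pi_0L_{K(n)}(E\sm R_0)/\mxi, \]
and let $\Lm^+$ be the augmentation ideal.  The group $\Gm$ acts on
$\Lm$ with open stabilisers.

Let $L$ be an algebraically closed field containing $\Fq$.  A family
$f$ of elements $f_\nu\in\pi_{2k_\nu}E(L)$ gives an $E_\infty$ map
$R_0\to E(L)$, and hence an $\Fq$-algebra map $x_f\colon\Lm\to L$.

\begin{lemma}\label{lem-cofree}
 The construction $f\mapsto x_f$ is a $\Gm_0$-equivariant bijection
 onto the set of $\Fq$-algebra maps $\Lm\to L$.
\end{lemma}
\begin{proof}
 As $E$ is $2$-periodic, $\pi_0L_{K(n)}(E\sm R_0)$ is the completion
 of a free algebra for Rezk's monad $\mathbb{T}$ of power
 operations~\cite{re}.  The cofreeness theorem~\cite[Section 3]{bsy}
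 says that for any $\mathbb{T}$-algebra $B$, reduction modulo $\mxi$
 identifies $\mathbb{T}$-algebra maps $B\to\pi_0E(L)$ with
 $\Fq$-algebra maps $B/\mxi\to L$.  Equivariance holds because $\Gm_0$
 acts trivially on $\pi_0E(L)/\mxi$.
\end{proof}

\begin{proposition}\label{prop-stab}
 If $k\neq 0$, then every nonzero $f\in\pi_{2k}E(L)$ has finite
 stabiliser in $\Gm_0$.
\end{proposition}
\begin{proof}
 Torsion subgroups of $\Gm_0$ are finite, so we suppose that $f$ is
 fixed by an element $g$ of infinite order, and show that $f=0$.
 Choose a maximal subfield $F\subset\Delta$ containing $g$.  The
 action of $\OO_F$ makes our formal group over $L$ into a formal
 $\OO_F$-module of height one.  It therefore lifts to a Lubin--Tate
 module~\cite{lt} over the integers of a finite extension $\KK$ of
 $W(L)[1/p]$.  The classifying map $\chi\colon\pi_0E(L)\to\KK$ is
 fixed by $g$.  Moreover, $g$ acts on the line $\pi_2E(L)\ot_\chi\KK$
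 by the image $\lambda$ of $g^{\pm 1}$ under an embedding $F\to\KK$.
 In particular, $\lambda$ is not a root of unity.

 Put $S_r=E(L)^0(B\Sg_r)\ot_\chi\KK$ and
 $M_r=\tilde E(L)^0(D_rS^{2k})\ot_\chi\KK$, so that $M_r$ is free of
 rank one over $S_r$.  We claim that for $r>0$, every eigenvalue of
 $g$ on $M_r$ is a root of unity times $\lambda^{ka}$ for some $a>0$.
 By character theory~\cite{hkr}, $S_r$ is a finite \'etale
 $\KK$-algebra, so $g$ acts on it with finite order.  Its geometric
 points correspond to $\mathbb{Z}_p^n$-sets of order $r$.  The Euler
 class $c$ of $V_r-1$ is nonzero at the transitive ones (see the proof
 of~\cite[Proposition 9.1]{st}), and the others come from subgroups
 $\Sg_a\times\Sg_{r-a}$.  We thus have an equivariant injection
 \[ M_r\to M_r[c^{-1}]\oplus\bigoplus_{0<a<r}M_a\ot M_{r-a}. \]
 The inclusion of the diagonal line in $V_r$ induces an equivariant
 isomorphism $M_r[c^{-1}]\simeq S_r[c^{-1}]\ot M_1$.  The claim
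 follows by induction on $r$.

 In particular, $g$ has no nonzero invariants in $M_r$.  The total
 power $P_r(f)\in\tilde E(L)^0(D_rS^{2k})$ is invariant, so it maps to
 zero in $M_r$.  Its value on any homology class therefore lies in
 $\ker(\chi)\subseteq\mxi$.  As this holds for all $r>0$, we have
 $x_f=x_0$ on the free algebra with one generator.
 Lemma~\ref{lem-cofree} gives $f=0$.
\end{proof}

\begin{corollary}\label{cor-stab}
 A ring map from $\Lm$ to a field that does not kill $\Lm^+$ has
 finite stabiliser in $\Gm$.
\end{corollary}
\begin{proof}
 The stabiliser fixes $\Fq$, so it lies in $\Gm_0$.  After enlarging
 the field, the map is $x_f$ for a family $f$ with some nonzero
 member.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 Let $R_0\to R$ be the free $E_\infty$ ring on all classes of nonzero
 even degree in $\pi_*R$.  As $E\sm T\sm R_0$ is $K(n)$-local, there
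 is an equivariant ring map $\Lm\to E_0(T\sm R_0)/\mxi$.  For each
 invariant $a\in\Lm^+$, Lemma~\ref{lem-frob} gives a class
 $\tilde a\in\pi_0(T\sm R_0)$ lifting the image of a power of $a$.  By
 Corollary~\ref{cor-stab}, Theorem~\ref{thm-iso} applies to
 $(T\sm R_0)[\tilde a^{-1}]$.  All modules over this ring therefore
 lie in $\CN(MU)$.

 We claim that some finite Koszul complex
 $(T\sm R)/(\tilde a_1,\ldots,\tilde a_r)$ is zero.  Suppose not.  By
 (N2), these complexes remain nonzero after smashing with $E$, and so
 give nonzero compact $K(n)$-local modules over $R'=L_{K(n)}(E\sm R)$.
 By~\cite[Section 5]{bsy}, there is a perfect $\Fq$-algebra $B$ and a
 map of $E_\infty$ $E$-algebras $R'\to E(B)$ that detects nilpotence.
 In particular, it kills no nonzero compact module.  It follows that
 no finite set of invariants in $\Lm^+$ generates the unit ideal of
 $B$.  There is thus a map from $B$ to an algebraically closed field
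 $L$ that kills all these invariants.

 Every element of $\Lm^+$ is a root of the monic polynomial whose
 roots form its $\Gm$-orbit, and the lower coefficients of that
 polynomial are invariants in $\Lm^+$.  The map $\Lm\to L$ therefore
 kills $\Lm^+$.  By Lemma~\ref{lem-cofree}, the map $R\to E(L)$
 vanishes in all nonzero even degrees.  It also vanishes in odd
 degrees, contrary to our hypothesis.  This proves the claim.

 The claim implies that the smash product over $T\sm R$ of the fibres
 of the maps $T\sm R\to(T\sm R)[\tilde a_j^{-1}]$ is zero.  Thus
 $T\sm R$ is built by finitely many cofibrations from modules over
 these localisations, and lies in $\CN(MU)$.

 Now let $Z$ be a $K(n)$-acyclic $R$-module.  The spectrum $T\sm MU$
 is Bousfield equivalent to $K(n)$ (see~\cite{ho}), so
 $T\sm Z\sm W=0$ for all $W\in\CN(MU)$.  Taking $W=T\sm R$ and passing
 to a retract, we find that $T\sm Z=0$.  Applying this to the fibre of
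 $M\to L_{K(n)}M$ gives $L_{T(n)}M=L_{K(n)}M$.

 In case (a), a unit has nonzero image under any ring map to $E(L)$.
 In case (b), the class $v_1^t\in\pi_*(R/p)$ lifts to $\pi_*R$, and
 the lift maps to $v_1^t\neq 0$ in $\pi_*E(L)/p$.  In both cases the
 hypothesis holds at every height.  The fibre of $M\to L_nM$ is then
 rationally trivial and $T(j)$-acyclic for $1\leq j\leq n$, so
 $L_n^fM=L_nM$.
\end{proof}

\end{document}
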